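\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qun}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\lfi}{\mathfrak{k}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\bfm}{\mathbf{m}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Irr}{Irr}
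\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Representation growth in type $A$]{The degree of representation
  growth of arithmetic groups and compact $p$-adic analytic groups of
  type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the representation zeta function of an arithmetic group
  of type $A_{n-1}$ with the Congruence Subgroup Property has abscissa
  of convergence $2/(n-1)$ for $3 \leq n \leq 7$. This formula fails
  for every $n \geq 9$. For all $n \geq 5$ the abscissa lies between
  $1/4$ and $1/2$; the best bounds available before were $1/15$
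  and~$2$. For a compact discrete valuation ring $\lri$ of
  characteristic~$0$, we prove that the abscissa of $\SL_n(\lri)$
  equals $2/n$ if and only if $n \leq 7$.

  The upper bounds come from an estimate for the volume of a family of
  co-adjoint orbits in terms of the eigenvalues and spectral
  projections of its generic member. It applies without a
  classification of the orbits.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
For a group $G$, let $\Irr(G)$ be the set of characters of its finite
dimensional irreducible complex representations, continuous ones if
$G$ carries a topology. Suppose that the number $R_N(G)$ of characters
of degree at most $N$ is bounded by a polynomial in $N$. Then the
\emph{representation zeta function}
$$
\zeta_G(s) = \sum_{\chi \in \Irr(G)} \chi(1)^{-s}
$$
has a finite \emph{abscissa of convergence} $\alpha(G)$. If $\Irr(G)$
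is infinite, this is the least number such that $R_N(G) =
O(N^{\alpha(G)+\epsilon})$ for all $\epsilon > 0$. Commensurable
groups have the same abscissa; see \cite[Corollary~4.5]{LaLu08}.

Let $\mathbf{G}$ be a connected, simply connected, absolutely almost
simple group over a number field. By an arithmetic subgroup we mean a
group $\Gamma$ commensurable to the group of $S$-integral points of
$\mathbf{G}$, and by the Congruence Subgroup Property (CSP) we mean
that the congruence kernel is finite. In the presence of the CSP,
$\alpha(\Gamma)$ is finite~\cite{LuMa04} and rational~\cite{Av11}.
Avni, Klopsch, Onn and Voll proved that it depends only on the absolute
root system of $\mathbf{G}$; see \cite[Theorem~1.1]{AKOV16}, where the
determination of these constants is posed as an open problem. For type
$A_{n-1}$ with $n \geq 3$ it is therefore enough to study $\SL_n(\Z)$.
By \cite[Proposition~1.3]{LaLu08} one has
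\begin{equation}\label{equ:euler}
  \zeta_{\SL_n(\Z)}(s) = \zeta_{\SL_n(\C)}(s)
  \prod_{p \text{ prime}} \zeta_{\SL_n(\Z_p)}(s).
\end{equation}
The first factor counts rational representations and has abscissa
$2/n$; see \cite[Theorem~5.1]{LaLu08}.

To our knowledge, the global abscissa has been determined for two root
systems only. It equals $2$ in type $A_1$ \cite[Theorem~10.1]{LaLu08}
and $1$ in type $A_2$ \cite[Theorem~C]{AKOV13}. The local abscissa
$\alpha(\SL_n(\Z_p))$ is known to be $1$, $2/3$ and $1/2$ for $n = 2$,
$3$ and $4$; see \cite{Ja06}, \cite{AKOV13} and \cite{Zo17}. In each
of the three local cases the value is read off from an explicit
formula. For large $n$ such formulae are not available.

For general $n$, Larsen and Lubotzky \cite[Theorem~8.1]{LaLu08} gave
the lower bound $1/15$ for the local and the global abscissa. Aizenbud
and Avni \cite{AiAv16,AiAv18} related upper bounds to the
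singularities of representation varieties of surface groups, and
obtained the bound~$22$. Budur~\cite{Bu21} lowered it to $2$ by
treating genus two; see also \cite{BuZo20}. Herbig, Schwarz and
Seaton~\cite{HeScSe24} extended his result to all semisimple groups. A
surface of genus $g$ detects convergence at $s = 2g-2$, so that this
approach ends at $s = 2$.

\subsection{Main results}
Throughout, we put $\nu = \lfloor n^2/4 \rfloor$. Our first theorem
contains \cite[Theorem~C]{AKOV13} as the case $n=3$.

\begin{thmABC}\label{thmABC:global}
  Let $n \geq 3$, and let $\Gamma$ be an arithmetic group of type
  $A_{n-1}$, defined over a number field, which has the CSP.
  \begin{enumerate}
  \item If $n \leq 7$, then $\alpha(\Gamma) = 2/(n-1)$.
  \item If $n \geq 8$, then
    $$
    \max \left\{ \frac{2}{n-1}, \frac{\nu+1}{n^2-1} \right\}
    \leq \alpha(\Gamma) \leq \frac{1}{2}.
    $$
    In particular, $\alpha(\Gamma) > 2/(n-1)$ for all $n \geq 9$.
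  \end{enumerate}
\end{thmABC}

\begin{rem}
  The abscissae in types $A_3$, $A_4$, $A_5$ and $A_6$ are thus $2/3$,
  $1/2$, $2/5$ and $1/3$. For every $n \geq 5$ one has $1/4 <
  \alpha(\Gamma) \leq 1/2$. Since equality holds for $n=5$, the upper
  bound is the best one that is uniform in this range. Inner and outer
  forms are both covered.
\end{rem}

In the local case we find the exact range in which the pattern $1$,
$2/3$, $1/2$ continues.

\begin{thmABC}\label{thmABC:local}
  Let $n \geq 2$, and let $\lri$ be a compact discrete valuation ring
  of characteristic~$0$.
  \begin{enumerate}
  \item If $n \leq 7$, then $\alpha(\SL_n(\lri)) = 2/n$.
  \item If $n \geq 8$, then
    $$
    \frac{2}{n} < \frac{\nu}{n^2-1} \leq \alpha(\SL_n(\lri))
    \leq \frac{1}{2} - \frac{1}{n^2}.
    $$
  \end{enumerate}
\end{thmABC}

\begin{rem}
  There is no restriction on the residue field or on the ramification
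  of~$\lri$. The norm-$1$ group of a local central division algebra of
  degree $n$ has abscissa $2/n$ for all $n$; see
  \cite[Theorem~7.1]{LaLu08}. Hence $n=8$ is the first degree in which
  the abscissa distinguishes the split form from the anisotropic one.
\end{rem}

\subsection{Discussion of results and techniques}
The Kirillov orbit method, in the form given in \cite{AKOV13}, turns
the local problem into the convergence of a sum over matrices $x$ taken
modulo integral matrices. Each $x$ is weighted by a power of the size
of its orbit. After a principalisation of ideals, the sum falls into
families, and we have to compare the volume of a family with the size
of the orbits in it. We do not compute the principalisation. Instead
we express the volume through a \emph{tangent lattice} at the generic
member of the family, and we estimate this lattice in a basis of
eigenvectors.

The main observation is Lemma~\ref{lem:projections}. If $x$ is generic
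in its coset, then each spectral projection of $x$ is bounded by the
distance from the corresponding eigenvalue to the other eigenvalues.
Consequently the standard lattice is close to a lattice spanned by
eigenvectors. Counting such lattices gives the bound $1/2$. For $n
\leq 7$ we need a finer count, in terms of the ring of diagonal
matrices which preserve the lattice; see
Proposition~\ref{pro:lattices}(3).

Several ingredients adapt known ideas. Proposition~\ref{pro:lattices}(2)
is an infinitesimal form of Birkhoff's count of subgroups of finite
abelian $p$-groups~\cite{Bi35}. The use of a generic multiplier in
part~(3) is modelled on the dimension count for affine Springer
fibres~\cite{KaLu88,GoKoMa06}. Describing the terms of a $p$-adic
integral by arcs is standard; cf.~\cite{De87,EiLaMu04}. The matrices
behind our lower bounds are close in spirit to those used in
\cite[Section~8]{LaLu08}, and we separate their orbits by an
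intertwining argument familiar from the construction of supercuspidal
representations. The iterated Clifford theory in
Section~\ref{sec:clifford} follows the pattern of \cite{Av11,AKOV16}.
It simplifies in type $A$ because all stabilisers are unit groups of
orders.

We do not determine the local or the global abscissa for any $n \geq
8$. The inequality \eqref{equ:D_lower} uses only the maximal minors of
$\ad x$, and we suspect that this accounts for the gap between $1/4$
and $1/2$.

\begin{qun}
  Is $\alpha(\SL_n(\lri)) = \nu/(n^2-1)$ for all $n \geq 8$? Is
  $\alpha(\SL_8(\Z)) = 2/7$?
\end{qun}

The second question would have a positive answer if
Proposition~\ref{pro:lattices}(3) held for $n=8$.

\subsection{Organisation and notation}
Part~\ref{part:volumes} contains the volume estimates.
Section~\ref{sec:lattices} concerns lattices in $K^n$,
Section~\ref{sec:tangent} concerns tangent lattices, and
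Section~\ref{sec:poincare} transfers the results to $p$-adic Poincar\'e
series. In Part~\ref{part:applications} we construct representations
(Section~\ref{sec:lower}), pass from congruence subgroups to
$\SL_n(\Z_p)$ (Section~\ref{sec:clifford}) and prove the two theorems
(Section~\ref{sec:proofs}).

We fix $n \geq 2$ and put $d = n^2-1$. It is convenient to name the
upper bounds that we are to prove:
$$
(\beta_n,\gamma_n) =
\begin{cases}
  \big(2/n,\; 2/(n-1)\big) & \text{if } n \leq 7,\\
  \big(1/2 - 1/n^2,\; 1/2\big) & \text{if } n \geq 8.
\end{cases}
$$
The variable $s$ is real and positive. The letter $C$ denotes positive
constants which may depend on $n$ and $s$, but not on the prime $p$.
The Pontryagin dual of a compact abelian group $A$ is $\widehat{A}$.

In Sections~\ref{sec:lattices} and~\ref{sec:tangent}, $K$ is a complete
discretely valued field whose residue field has characteristic~$0$. We
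write $\val$ for its normalised valuation, $O$ for its valuation ring,
$\pi$ for a uniformiser and $\len$ for the length of an $O$-module. The
\emph{volume} of a lattice $\Lambda \subset K^m$ is
$$
\vol \Lambda = \len \big(\Lambda/(\Lambda \cap O^m)\big)
- \len \big(O^m/(\Lambda \cap O^m)\big).
$$
A derivation $\partial$ of $K$ is \emph{logarithmic} if $\val(\partial
a) \geq \val(a)$ for all $a \in K$. The logarithmic derivations form an
$O$-module. We apply them to vectors and matrices entry by entry.

\part{Volume estimates}\label{part:volumes}

\section{Lattices and their multiplier rings}\label{sec:lattices}

We regard $K^n$ as a ring, with primitive idempotents $\epsilon_1,
\dots, \epsilon_n$. Let $L \subseteq O^n$ be a lattice which projects
onto $O$ in every co-ordinate, and put $M = O^n/L$. The multiplier ring
of $L$ and its colength are
$$
R = \{ \tau \in K^n \mid \tau L \subseteq L \} \subseteq O^n,
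\qquad \delta = \len(O^n/R).
$$
Let $c_i$ be the least integer with $\pi^{c_i} \epsilon_i \in L$, and
put $c'_l = \# \{ i \mid c_i > l \}$ for $l \geq 0$. Let $H \subseteq
\Hom_O(L,M)$ be the submodule generated by the maps
$$
f \mapsto \partial f + L \quad (\partial \text{ logarithmic}), \qquad
f \mapsto \sigma f + L \quad (\sigma \in O^n).
$$
Maps of the first kind are $O$-linear because $\partial O \subseteq O$.
The number $\ell = \len H$ measures the dimension of a family of
lattices with generic member $L$.

\begin{pro}\label{pro:lattices}
  The following inequalities hold.
  \begin{enumerate}
  \item $\sum_{l \geq 0} c'_l \leq 2\delta$.
  \item $\ell \leq \frac14 \sum_{l \geq 0} (c'_l)^2$.
  \item If $n \leq 7$, then $\ell \leq \frac{16}{7} \delta$.
  \end{enumerate}
\end{pro}

\subsection{Triangular bases}
We apply Gaussian elimination, always choosing a pivot of least
valuation. After a permutation of the co-ordinates, this gives an
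$O$-basis of $L$ of the form
$$
v_a = \pi^{\lambda_a} u_a, \qquad
u_a = \epsilon_a + \sum_{b>a} u_{ab} \epsilon_b, \qquad
1 \leq a \leq n,
$$
with $u_{ab} \in O$ and $0 = \lambda_1 \leq \dots \leq \lambda_n$. An
element of $L$ whose first $a-1$ co-ordinates vanish is a combination
of $v_a, \dots, v_n$. In particular, $\lambda_a \leq c_a$. The $u_a$
form a basis of $O^n$, so that $M \cong \bigoplus_b
O/\pi^{\lambda_b}O$. By inspecting the generators of $H$ we see that
\begin{equation}\label{equ:box}
  \phi(v_a) \in \pi^{\lambda_a} M \quad \text{and} \quad
  \phi(\pi^{c_a} \epsilon_a) = 0 \qquad \text{for all } \phi \in H.
\end{equation}
As the residue field is infinite, we may fix $w \in L$ all of whose
co-ordinates are units.

\begin{proof}[Proof of Proposition~\ref{pro:lattices}(1) and (2)]
  The inclusion $Rw \subseteq L$ gives $\delta \geq \len M$. The dual
  lattice $L^\vee$, with respect to the standard bilinear form, is also
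  an $R$-module, and its $i$-th projection is $\pi^{-c_i} O$. The same
  argument therefore gives
  $$
  \delta \geq \len \Big( \big( \bigoplus\nolimits_i \pi^{-c_i} O \big)
  / L^\vee \Big) = \sum\nolimits_i c_i - \len M.
  $$
  Adding the two inequalities proves (1).

  Suppose that $\phi \in H$ vanishes on $v_{a+1}, \dots, v_n$. Modulo
  these vectors, $\pi^{c_a} \epsilon_a$ equals $\pi^{c_a - \lambda_a}
  v_a$. By \eqref{equ:box}, the element $\phi(v_a)$ lies in the
  submodule of $\pi^{\lambda_a} M$ killed by $\pi^{c_a-\lambda_a}$. This
  submodule has length $\sum_{\lambda_a \leq l < c_a} \lambda'_l$, where
  $\lambda'_l = \# \{ b \mid \lambda_b > l \}$. Summing over $a$ we get
  $\ell \leq \sum_l (c'_l - \lambda'_l) \lambda'_l$, and (2) follows.
\end{proof}

\subsection{Generic multipliers}
We now prepare the proof of part (3). For $a \neq b$ and for $b \geq 2$,
respectively, put
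$$
z_{ab} = \min_{\tau \in R} \val(\tau_a - \tau_b), \qquad
z_b = \max_{a<b} z_{ab}, \qquad X_b = \max \{ \lambda_b, z_b \}.
$$
Note that $z_{ac} \geq \min \{ z_{ab}, z_{bc} \}$. Let $P_b$ be the
least value of $\val(\rho_b)$ for $\rho \in R$ with $\rho_1 = \dots =
\rho_{b-1} = 0$. For such $\rho$ we have $\val(\rho_b) \geq z_b$ by
definition, and $\val(\rho_b) \geq \lambda_b$ because $\rho w \in L$.
Since $P_1 = 0$, it follows that
\begin{equation}\label{equ:pivots}
  \delta = \sum_{b \geq 2} P_b \qquad \text{and} \qquad P_b \geq X_b.
\end{equation}

\begin{lem}\label{lem:entries}
  There are integers $m_{ab}$, for $2 \leq a < b \leq n$, such that
  \begin{align}
    \ell & \leq \delta + \sum_{b \geq 2} (\lambda_b - X_b)
    + \sum_{2 \leq a < b} m_{ab}, \label{equ:ell} \\
    m_{ab} & \leq \min \{ \lambda_b - \lambda_a, X_a \},
    \label{equ:pair} \\
    m_{a,a+1} + m_{2,a+1} & \leq \lambda_{a+1} - \lambda_a + P_a
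    \qquad \text{for } 3 \leq a < n. \label{equ:adjacent}
  \end{align}
\end{lem}

\begin{proof}
  Choose $\tau \in R$ with $\val(\tau_a - \tau_b) = z_{ab}$ for all $a
  \neq b$. This is possible as the residue field is infinite. Put
  $$
  S = \{ \sigma \in O^n \mid \val(\sigma_a - \sigma_b) \geq z_{ab}
  \text{ for all } a \neq b \} \supseteq R.
  $$
  Then $\len(O^n/S) \geq \sum_b z_b$. For $\phi \in H$, consider the
  map $f \mapsto \phi(\tau f) - \tau \phi(f)$ from $L$ to $M$. It is
  multiplication by $\partial \tau \in S$ if $\phi$ comes from a
  derivation $\partial$, and it is zero if $\phi$ comes from $O^n$.
  Hence the submodule $H^\tau$ of those $\phi \in H$ which commute with
  $\tau$ satisfies
  \begin{equation}\label{equ:colength}
    \len(H/H^\tau) \leq \len(S/R) \leq \delta - \sum_{b \geq 2} z_b.
  \end{equation}

  Let $W_a \subseteq \pi^{\lambda_a} M$ consist of the values
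  $\phi(v_a)$, where $\phi \in H^\tau$ vanishes on $v_{a+1}, \dots,
  v_n$. Then $\len H^\tau = \sum_a \len W_a$. The vector $(\tau -
  \tau_a) v_a$ is a combination of $v_{a+1}, \dots, v_n$, so $\tau -
  \tau_a$ kills $W_a$. For $b>a$, the images of $\pi^{\lambda_a}
  (O\epsilon_b + \dots + O\epsilon_n)$ in $M$ form a $\tau$-stable
  filtration of $\pi^{\lambda_a} M$. Its $b$-th quotient is
  $O/\pi^{\lambda_b - \lambda_a} O$, on which $\tau$ acts as $\tau_b$.
  Let $n_{ab}$ be the length of the $b$-th quotient in the induced
  filtration of $W_a$. We obtain
  \begin{equation}\label{equ:nab}
    \len H^\tau = \sum_{1 \leq a < b} n_{ab}, \qquad
    n_{ab} \leq \min \{ \lambda_b - \lambda_a, z_{ab} \}.
  \end{equation}
  Define $m_{ab} = \min \{ n_{ab}, X_a \}$ for $a \geq 2$. Then
  \eqref{equ:pair} holds.

  Fix $b$ and $l \geq 0$, and suppose that $n_{ab} > l$ for some $a$.
  Then $l < \min \{ \lambda_b, z_b \}$. Let $a_0$ be the least such
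  index. Any other such index $a$ satisfies
  $$
  X_a \geq z_{a_0 a} \geq \min \{ z_{a_0 b}, z_{ab} \} > l,
  $$
  and hence $m_{ab} > l$. Summing over $l$ gives
  $$
  \sum_{1 \leq a<b} n_{ab} \leq \min \{ \lambda_b, z_b \}
  + \sum_{2 \leq a < b} m_{ab}.
  $$
  As $\min \{ \lambda_b, z_b \} - z_b = \lambda_b - X_b$, the
  inequality \eqref{equ:ell} follows from \eqref{equ:colength} and
  \eqref{equ:nab}.

  It remains to prove \eqref{equ:adjacent}, and it suffices to do so
  with $n_{ab}$ in place of $m_{ab}$. Choose $\rho \in R$ with $\rho_1
  = \dots = \rho_{a-1} = 0$ and $\val(\rho_a) = P_a$. Since $a \geq 3$,
  we have $\rho_2 = 0$ and so $\val(\rho_{a+1}) \geq z_{2,a+1} \geq
  n_{2,a+1}$. Write $\rho w = t_a v_a + \dots + t_n v_n$ with $t_i \in
  O$. Then $\val(t_a \pi^{\lambda_a}) = P_a$, and the next co-ordinate
  reads
  $$
  t_a \pi^{\lambda_a} u_{a,a+1}
  = \rho_{a+1} w_{a+1} - t_{a+1} \pi^{\lambda_{a+1}}.
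  $$
  Because $\lambda_{a+1} \geq n_{2,a+1}$, we deduce that
  $\val(u_{a,a+1}) \geq n_{2,a+1} - P_a$.

  A generator of $H$ sends $v_a$ to the class of $\pi^{\lambda_a}
  \partial u_a$ or of $\pi^{\lambda_a} (\sigma - \sigma_a) u_a$. In both
  vectors the first $a$ co-ordinates vanish and the next one lies in
  $\pi^{\lambda_a} u_{a,a+1} O$. Thus either $n_{a,a+1} \leq
  \lambda_{a+1} - \lambda_a - \val(u_{a,a+1})$, and we are done, or
  $n_{a,a+1} = 0$. In the latter case \eqref{equ:adjacent} follows from
  $n_{2,a+1} \leq \lambda_{a+1}$ and $\lambda_a \leq P_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:lattices}(3)]
  Replacing $L$ by $L \oplus O^{7-n}$ changes neither $\ell$ nor
  $\delta$, so we may assume that $n = 7$. We add up the inequalities
  of Lemma~\ref{lem:entries} with the following weights.
  $$
  \begin{array}{l|ccccc|cccc|ccc|cc|c}
    ab & 23 & 24 & 25 & 26 & 27 & 34 & 35 & 36 & 37 & 45 & 46 & 47
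    & 56 & 57 & 67 \\ \hline
    m_{ab} \leq \lambda_b - \lambda_a
    & 7 & 5 & 1 & 0 & 0 & 5 & 7 & 0 & 0 & 3 & 7 & 0 & 7 & 2 & 7 \\
    m_{ab} \leq X_a
    & 0 & 0 & 2 & 7 & 7 & 0 & 0 & 7 & 7 & 0 & 0 & 7 & 0 & 5 & 0
  \end{array}
  $$
  In addition we use \eqref{equ:adjacent} with weight $2$ for $a=3$ and
  with weight $4$ for $a=4$. Every $m_{ab}$ then has total weight $7$,
  and we obtain
  \begin{multline*}
    7 \sum_{b \geq 2} \lambda_b + 7 \sum_{2 \leq a<b} m_{ab} \leq
    -6\lambda_2 + 5\lambda_4 + 13\lambda_5 + 14\lambda_6 + 16\lambda_7 \\
    + 16X_2 + 14X_3 + 7X_4 + 5X_5 + 2P_3 + 4P_4.
  \end{multline*}
  Put $X = \sum_{b \geq 2} X_b$. We have $13\lambda_5 + 14\lambda_6
  \leq 11\lambda_5 + 16\lambda_6$ and $0 \leq \lambda_b \leq X_b$. By
  \eqref{equ:pivots}, the right hand side is therefore at most
  $$
  16X + 2(P_3 - X_3) + 4(P_4 - X_4) \leq 12X + 4\delta.
  $$
  Now \eqref{equ:ell} gives $7\ell \leq 11\delta + 5X \leq 16\delta$.
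\end{proof}

\section{Tangent lattices}\label{sec:tangent}

Put $E = \Mat_n(O)$. For $x \in \Mat_n(K)$, let $\val(x)$ be the least
valuation of an entry, and define
$$
D(x) = \len \big( (E + [x,E])/E \big), \qquad
T(x) = \{ \partial x \mid \partial \text{ logarithmic} \}.
$$
The number $D(x)$ depends only on the coset $x+E$. It is the maximum of
$-\val(\mu)$ over all minors $\mu$ of $\ad x$, including the empty
minor $1$. The set $T(x)$ is an $O$-submodule of $\pi^{\val(x)} E$.

\begin{dfn}
  A matrix $x \in \Mat_n(K)$ is \emph{generic} if $T(x) \supseteq E$,
  $\Tr(x) \in O$ and $x$ has $n$ distinct eigenvalues in an algebraic
  closure of $K$. We then call $T(x)$ its \emph{tangent lattice}.
\end{dfn}

\begin{pro}\label{pro:tangent}
  Let $x$ be generic, and put $N = -\val(x)$. Then
  \begin{align}
    \vol T(x) + N/2 & \leq (1 + \gamma_n/2) \, D(x), \label{equ:gamma} \\
    \vol T(x) & \leq (1 + \beta_n/2) \, D(x). \label{equ:beta}
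  \end{align}
\end{pro}

We first reduce to the split case. Let $K'$ be a finite extension of
$K$ with ramification index $e$. It is tamely ramified, so its
valuation ring is $O[a,\pi']$, where the minimal polynomial of $a$ is
separable modulo $\pi$ and $\pi'$ is a uniformiser with $(\pi')^e \in
O[a]$. Differentiating these two relations shows that the unique
extension of a logarithmic derivation to $K'$ is logarithmic. On
passing to $K'$, the numbers $D(x)$ and $N$ are multiplied by $e$, and
$\vol T(x)$ is multiplied by at least $e$. Hence we may assume, for the
rest of this section, that the eigenvalues $h_1, \dots, h_n$ of $x$ lie
in $K$. Let $e_1, \dots, e_n$ be the spectral projections.

\subsection{Spectral projections}
We write $\lvert \cdot \rvert$ for an absolute value associated to
$\val$, and also for the resulting maximum norm on matrices.

\begin{lem}\label{lem:projections}
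  If $x$ is generic, then $\lvert e_i \rvert \leq \lvert h_i - h_j
  \rvert$ for all $i \neq j$.
\end{lem}

\begin{proof}
  Put $S_i = \sum_{j \neq i} e_j/(h_i - h_j)$. Differentiating the
  relations $xe_i = e_ix = h_ie_i$ and $e_i^2 = e_i$ gives
  $$
  \partial h_i = \Tr(e_i \, \partial x), \qquad
  \partial e_i = e_i (\partial x) S_i + S_i (\partial x) e_i.
  $$
  Every $\xi \in E$ is of the form $\partial x$ with $\partial$
  logarithmic. The first formula thus yields $\lvert \Tr((e_i - e_j)\xi)
  \rvert \leq \lvert h_i - h_j \rvert$ for all $\xi \in E$, that is,
  \begin{equation}\label{equ:difference}
    \lvert e_i - e_j \rvert \leq \lvert h_i - h_j \rvert.
  \end{equation}
  The second formula yields $\lvert e_i \xi S_i + S_i \xi e_i \rvert
  \leq \lvert e_i \rvert$ for all $\xi \in E$. Choose column vectors
  $f,f' \in O^n$ with $\lvert f^{\mathrm{t}} e_i f' \rvert = \lvert e_i
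  \rvert$ and $\lvert f^{\mathrm{t}} S_i f' \rvert = \lvert S_i \rvert$;
  they exist because the residue field is infinite. For $\xi = f'
  f^{\mathrm{t}}$ we have
  $$
  f^{\mathrm{t}} (e_i \xi S_i + S_i \xi e_i) f'
  = 2 (f^{\mathrm{t}} e_i f') (f^{\mathrm{t}} S_i f').
  $$
  Therefore $\lvert S_i \rvert \leq 1$. Put $\sigma_i = \sum_{j \neq i}
  1/(h_i - h_j)$. By \eqref{equ:difference} we have $S_i - \sigma_i e_i
  \in E$, and hence
  \begin{equation}\label{equ:sigma}
    \lvert \sigma_i \rvert \, \lvert e_i \rvert \leq 1
    \qquad \text{for all } i.
  \end{equation}

  Now suppose that $\lvert e_i \rvert > \lvert h_i - h_j \rvert$ for
  some $i \neq j$. Consider the closed disc of radius $\lvert h_i - h_j
  \rvert$ about $h_i$. By \eqref{equ:difference}, all eigenvalues $h_l$
  in this disc satisfy $\lvert e_l \rvert = \lvert e_i \rvert$. Let
  $\varrho$ be the least distance between two of them, and let $h_{l_0}$
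  be one at which it is attained. Put $\mathcal{C} = \{ l \mid \lvert
  h_l - h_{l_0} \rvert \leq \varrho \}$. By \eqref{equ:sigma}, we have
  $\lvert \sigma_l \rvert < 1/\varrho$ for $l \in \mathcal{C}$. So
  $$
  \sum_{l \in \mathcal{C}} (h_l - h_{l_0}) \sigma_l
  = \sum_{l \in \mathcal{C}} \, \sum_{l' \neq l}
  \frac{h_l - h_{l_0}}{h_l - h_{l'}}
  $$
  lies in $\pi O$. The terms with $l' \notin \mathcal{C}$ also lie in
  $\pi O$. The terms with $l' \in \mathcal{C}$ add up to
  $\binom{\# \mathcal{C}}{2}$, which is a unit. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:tangent}}
Write $x = g^{-1} h g$ with $h = \operatorname{diag}(h_1, \dots, h_n)$.
We scale the rows of $g$ so that the lattice $L = gO^n$ projects onto
$O$ in every co-ordinate, and we use the notation of
Section~\ref{sec:lattices} for $L$. Conjugation by $g$ preserves
volumes in $\Mat_n(K)$ and carries $E$ to $\End(L)$. It carries $e_i$
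to $\epsilon_i$, so $c_i = -\val(e_i)$.

Put $r_{ij} = -\val(h_i - h_j)$ for $i \neq j$. By
Lemma~\ref{lem:projections},
\begin{equation}\label{equ:conductor}
  0 \leq c_i \leq r_{ij} \qquad \text{for all } i \neq j.
\end{equation}
Let $r = \max r_{ij}$. For $0 \leq l < r$, the relation $\val(h_i -
h_j) \geq -l$ partitions $\{1, \dots, n\}$ into $k_l \geq 2$ classes.
Let $a_l$ be the number of ordered pairs $(i,j)$ lying in different
classes. For any partition into $k \geq 2$ classes of sizes $n_1,
\dots, n_k$ one has
\begin{equation}\label{equ:partition}
  n^2 - \sum\nolimits_j n_j^2 \geq (k-1)(2n-k)
  \geq \max \{ n(k-1), (n-1)k \}.
\end{equation}
By \eqref{equ:conductor}, every $i$ with $c_i > l$ forms a class on its
own. Thus $c'_l \leq k_l$ for $l<r$, and $c'_l = 0$ for $l \geq r$. We
put
$$
\Delta = \sum_{i \neq j} r_{ij} = \sum_{l<r} a_l, \qquad
\Theta = \sum_{b \geq 2} \min_{a<b} r_{ab} = \sum_{l<r} (k_l - 1).
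$$

Decompose $\Mat_n(K) = \mathfrak{t} \oplus \mathfrak{m}$ into diagonal
matrices and matrices with zero diagonal. The map $\ad h$ kills
$\mathfrak{t}$ and increases volumes in $\mathfrak{m}$ by $\Delta$.
Since $\End(L)$ has volume $0$ and $\End(L) \cap \mathfrak{t} = R$ has
volume $-\delta$, the projection of $\End(L)$ to $\mathfrak{m}$ has
volume $\delta$. As $\End(L)$ is self-dual under the trace form,
$\End(L) \cap \mathfrak{m}$ has volume $-\delta$. Therefore
\begin{equation}\label{equ:D_lower}
  D(x) \geq \vol [h,\End(L)] - \vol (\End(L) \cap \mathfrak{m})
  = \Delta + 2\delta.
\end{equation}

Next we bound the tangent lattice. For a logarithmic derivation
$\partial$ we have
$$
g (\partial x) g^{-1} = \partial h + [h,\eta], \qquad
\eta = (\partial g) g^{-1}.
$$
The diagonal matrix $\partial h$ has integral trace and satisfies
$\val(\partial h_a - \partial h_b) \geq -r_{ab}$. Taking, for each $b
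\geq 2$, an index $a<b$ which minimises $r_{ab}$, we see that $\partial
h$ lies in a fixed lattice of volume $\Theta$ in $\mathfrak{t}$.
Moreover, $\eta f \equiv \partial f$ modulo $L$ for all $f \in L$. So
$\eta$ lies in the pre-image of $H$ under the map $\Mat_n(K) \to
\Hom_O(L,K^n/L)$. This pre-image has volume $\ell$ and contains the
integral diagonal matrices. Its projection to $\mathfrak{m}$ thus has
volume at most $\ell$, and we conclude that
\begin{equation}\label{equ:T_upper}
  \vol T(x) \leq \Theta + \Delta + \ell.
\end{equation}

As $\Tr(x) \in O$, we have $\val(h_i) \geq -r$ for all $i$. From $x =
\sum_i h_i e_i$ and \eqref{equ:conductor} we get $N \leq 2r$. In view
of \eqref{equ:D_lower} and \eqref{equ:T_upper}, the inequality
\eqref{equ:gamma} will follow from
\begin{equation}\label{equ:goal}
  \sum_{l<r} k_l + \ell \leq \frac{\gamma_n}{2} \Delta
  + (2 + \gamma_n) \delta.
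\end{equation}

First suppose that $n \leq 7$. By \eqref{equ:partition} we have $\sum_l
k_l \leq \Delta/(n-1)$ and $\Theta \leq \Delta/n$. By
Proposition~\ref{pro:lattices}(3) we have $\ell \leq (2 + 2/n) \delta$.
This proves \eqref{equ:goal} and also \eqref{equ:beta}.

Now suppose that $n \geq 8$. By Proposition~\ref{pro:lattices}(1) and
(2), together with \eqref{equ:partition}, it suffices to show that
$$
\frac{(k-1)(2n-k)}{4} + \frac{5c}{4} - k - \frac{c^2}{4} \geq 0
\qquad \text{for } 2 \leq k \leq n, \ 0 \leq c \leq k.
$$
The left hand side is a concave function of $(k,c)$. At the vertices
$(2,0)$, $(2,2)$, $(n,0)$ and $(n,n)$ of the region it takes the values
$(n-5)/2$, $(n-2)/2$, $n(n-5)/4$ and~$0$. This proves
\eqref{equ:goal}. Finally, \eqref{equ:beta} follows from
\eqref{equ:gamma}, because $D(x) \leq n^2 N$. \qed

\section{Poincar\'e series}\label{sec:poincare}

Let $\lri$ be a compact discrete valuation ring of characteristic $0$
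with residue field of cardinality $q$, and put $\mfg = \spl_n(\lri)$.
For $\omega \in \widehat{\mfg}$, let $\Rad(\omega)$ be the radical of
the form $(y,y') \mapsto \omega([y,y'])$. Define
$$
\mcZ_\lri(s) = \sum_{\omega \in \widehat{\mfg}}
\lvert \mfg : \Rad(\omega) \rvert^{-1-s/2}.
$$
By \cite[Proposition~3.1]{AKOV13}, for all large $m$ the $m$-th
principal congruence subgroup of $\SL_n(\lri)$ has zeta function
$q^{dm} \mcZ_\lri(s)$. Hence $\mcZ_\lri(s)$ has abscissa of convergence
$\alpha(\SL_n(\lri))$.

Let $\lri = \Z_p$ with $p \nmid n$. The trace form identifies
$\widehat{\mfg}$ with $\spl_n(\Q_p)/\spl_n(\Z_p)$. The radical attached
to $x$ has index $p^{D(x)}$, where $D(x)$ is defined as in
Section~\ref{sec:tangent}. We say that $x$ has \emph{level} $N \geq 1$
if $\val(x) = -N$. We write $\mcZ_p^{\geq 2}(s)$ for the part of
$\mcZ_{\Z_p}(s)$ which comes from elements of level at least $2$.

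\begin{pro}\label{pro:poincare}
  For all primes $p$ outside a finite set depending only on $n$, the
  following hold.
  \begin{enumerate}
  \item The series $\mcZ_{\Z_p}(s)$ converges for $s > \beta_n$.
  \item If $s > \gamma_n$, then $\mcZ_p^{\geq 2}(s) \leq C
    p^{-1-\epsilon}$ for some $\epsilon > 0$ independent of $p$.
  \end{enumerate}
\end{pro}

\begin{proof}
  For $0 \leq j \leq n^2-n$, let $\mathcal{I}_j$ be the ideal of $j
  \times j$ minors of $\ad y$ on the $\Q$-variety $\spl_n \setminus
  \{0\}$. Note that $\mathcal{I}_0$ and $\mathcal{I}_1$ are the unit
  ideal. Let $\Phi \colon Y \to \spl_n \setminus \{0\}$ be a
  principalisation of $\prod_j \mathcal{I}_j$, defined over $\Q$, and
  let $Y_u$ be the components of its normal crossings divisor. Write
  $N_{uj}$ and $b_u - 1$ for the multiplicities of $Y_u$ in the
  pull-back of $\mathcal{I}_j$ and in the Jacobian of~$\Phi$. Call a set
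  $U$ of indices \emph{admissible} if some complex point of $Y$ lies on
  $Y_u$ precisely for $u \in U$. For such $U$, for $\bfm = (m_u) \in
  \N^U$ and for $N \in \N$, put $\lvert \bfm \rvert = \sum_u m_u$ and
  $$
  V(N,\bfm) = Nd - \sum_{u \in U} b_u m_u, \qquad
  D(N,\bfm) = \max_j \Big( jN - \sum_{u \in U} N_{uj} m_u \Big) \geq N.
  $$

  For almost all $p$ the principalisation has good reduction. We then
  use the decomposition behind Denef's formula; see
  \cite[Theorem~3.1]{De87}, \cite{VeZu08} and
  \cite[Section~4.1]{AKOV13}. Up to a null set, the primitive elements
  of $\spl_n(\Z_p)$ are partitioned into sets indexed by the pairs
  $(U,\bfm)$. The set indexed by $(U,\bfm)$ has measure at most $C
  p^{-\sum b_u m_u}$, and on it $\mathcal{I}_j$ has valuation $\sum_u
  N_{uj} m_u$. Writing $x = p^{-N} y$, we see that the elements of
  level $N$ contribute to $\mcZ_{\Z_p}(s)$ at most
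  \begin{equation}\label{equ:denef}
    C \sum_{U \text{ admissible}} \, \sum_{\bfm \in \N^U}
    p^{V(N,\bfm) - (1+s/2) D(N,\bfm)}.
  \end{equation}

  We claim that $V = V(N,\bfm)$ and $D = D(N,\bfm)$ satisfy
  \begin{equation}\label{equ:numerical}
    V \leq (1 + \beta_n/2) D \qquad \text{and} \qquad
    V + N/2 \leq (1 + \gamma_n/2) D.
  \end{equation}
  Choose a complex point which witnesses that $U$ is admissible. Choose
  local co-ordinates $t_1, \dots, t_d$ centred at it, such that $U$ is
  identified with a subset of $\{1, \dots, d\}$ and $Y_u$ is given by
  $t_u = 0$. Let $K = \C(a_1, \dots, a_d, \xi_{11}, \dots,
  \xi_{nn})(\!(\pi)\!)$, where the $a_j$ and $\xi_{ij}$ are independent
  variables. For $e \in \N$, substitute
  $$
  t_u = a_u \pi^{e m_u} \quad (u \in U), \qquad
  t_j = a_j \pi \quad (j \notin U)
  $$
  into the Taylor expansion of $\Phi$. This gives a primitive element
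  $y \in \spl_n(O)$. Put $x = \pi^{-eN} y + (\xi_{ij})$. Then $\val(x)
  = -eN$ and $D(x) = eD$.

  The derivations $\partial/\partial \xi_{ij}$ and $a_j \,
  \partial/\partial a_j$, applied to the coefficients of Laurent series,
  are logarithmic. The former show that $T(x) \supseteq E$. The trace
  of $x$ is integral, and its discriminant is a non-zero polynomial in
  the $\xi_{ij}$. So $x$ is generic. The latter derivations produce the
  elements $\pi^{-eN} t_j \, \partial \Phi/\partial t_j$ of $T(x)$.
  These span a lattice of volume $eV - (d - \# U)$ in $\spl_n(K)$. As
  $T(x)$ also contains the identity matrix, we have $\vol T(x) \geq eV
  - d$. We apply Proposition~\ref{pro:tangent}, divide by $e$ and let
  $e$ tend to infinity. This proves \eqref{equ:numerical}.

  If $s > \beta_n$, then by \eqref{equ:numerical} the exponent in
  \eqref{equ:denef} is at most $-(s-\beta_n)N/2$. It is also at most
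  $Nd - \lvert \bfm \rvert$. A suitable convex combination of the two
  bounds shows that it is at most $-\epsilon (N + \lvert \bfm \rvert)$,
  for some $\epsilon = \epsilon(n,s) > 0$. This proves~(1). If $s >
  \gamma_n$, the same argument bounds the exponent by $-N/2 - \epsilon
  (N + \lvert \bfm \rvert)$. Summing over $N \geq 2$ proves~(2).
\end{proof}

\part{Applications}\label{part:applications}

\section{Lower bounds}\label{sec:lower}

Let $\lri$ be as in Section~\ref{sec:poincare}, with field of fractions
$\lfi$ and uniformiser $\varpi$. Fix a character $\psi$ of $\lfi$ which
is trivial on $\lri$ but not on $\varpi^{-1} \lri$. For $k \geq 0$ put
$$
L_k = \lri^{\lfloor n/2 \rfloor} \oplus
\varpi^k \lri^{\lceil n/2 \rceil}, \qquad E_k = \End(L_k).
$$
Then $\varpi^k E_k \subseteq E_0 \subseteq \varpi^{-k} E_k$. The
$\GL_n(\lri)$-orbit of $L_k$ consists of at least $q^{k\nu}$ lattices,
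no two of which are homothetic.

Let $k \geq 1$. We call $x \in \Mat_n(\lfi)$ \emph{$k$-elliptic} for a
lattice $L$ if $\varpi^{2k} x$ preserves $L$ and acts irreducibly on
$L/\varpi L$. By Nakayama's lemma, the only lattices preserved by
$\varpi^{2k} x$ are then the multiples of $L$. The proportion of
matrices in $\Mat_n(\F_q)$ which act irreducibly is bounded below by
some $c = c(n) > 0$, independently of~$q$.

\begin{pro}\label{pro:lower_local}
  One has $\alpha(\SL_n(\lri)) \geq \max \{ 2/n, \nu/d \}$.
\end{pro}

\begin{proof}
  The characters of $\mfg = \spl_n(\lri)$ are the maps $\omega_x(y) =
  \psi(\Tr(xy))$, where $x \in \Mat_n(\lfi)$ is determined modulo $\lfi
  + E_0$. As $\ad x$ has rank at most $n^2-n$, each of the $q^{kd}$
  characters of $\mfg/\varpi^k \mfg$ has a radical of index at most
  $q^{k(n^2-n)}$. Hence $\mcZ_\lri(s) \geq q^{k(n-1)(1-ns/2)}$ for all
  $k$. This gives the bound $2/n$, which is due to Larsen and Lubotzky
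  \cite[Proposition~6.6]{LaLu08}.

  Let $L$ lie in the orbit of $L_k$, and let $x$ be $k$-elliptic for
  $L$. The lattice $\varpi^k \End(L) \cap \spl_n(\lfi)$ is contained in
  $\mfg$, with index $q^{kd}$, and it is isotropic for the form
  attached to $\omega_x$. Therefore $\lvert \mfg : \Rad(\omega_x)
  \rvert \leq q^{2kd}$. The group $\varpi^{-2k} \End(L)/(\varpi^{-2k}
  \lri + E_0)$ has order $q^{2kd}$, so we obtain at least $cq^{2kd}$
  characters from $L$.

  Suppose that $x'$ is $k$-elliptic for another lattice $L'$ in the
  orbit and that $\omega_x = \omega_{x'}$. Then $x' = x + \xi + z$ with
  $\xi \in E_0$ and $z \in \lfi$. The matrix $x + \xi$ is $k$-elliptic
  for $L$, and a comparison of eigenvalues gives $\varpi^{2k} z \in
  \lri$. So $\varpi^{2k} x'$ preserves $L$, and $L = L'$. Thus distinct
  lattices yield distinct characters, and
  $$
  \mcZ_\lri(s) \geq c q^{k\nu} q^{2kd} q^{-(2+s)kd} = c q^{k(\nu - sd)}.
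  $$
  For $s < \nu/d$ the right hand side tends to infinity with $k$.
\end{proof}

\begin{pro}\label{pro:lower_global}
  For $n \geq 3$ one has $\alpha(\SL_n(\Z)) \geq \max \{ 2/(n-1),
  (\nu+1)/d \}$.
\end{pro}

\begin{proof}
  For each non-trivial character of $\F_p^\times$, consider the
  functions on $\F_p^n \setminus \{0\}$ which transform by it under
  scaling. These spaces afford $p-2$ inequivalent irreducible
  representations of $\SL_n(\F_p)$, of degree $(p^n-1)/(p-1) \leq
  2p^{n-1}$. Since $\sum_p p^{1-(n-1)s}$ diverges at $s = 2/(n-1)$, the
  first bound follows.

  For the second bound, let $\lri = \Z_p$ with $p \nmid n$, and put $G
  = \SL_n(\Z_p)$. We have $1 + pE_1 = (1 + p\Z_p) \times P$, where $P =
  G \cap (1 + pE_1)$. The group $P$ is conjugate under $\GL_n(\Q_p)$ to
  the first congruence subgroup of $G$. So $\lvert G : P \rvert =
  \lvert \SL_n(\F_p) \rvert \leq p^d$.

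  A traceless matrix $x$ which is $1$-elliptic for $L_1$ defines a
  character $\theta_x(1+y) = \psi(\Tr(xy))$ of $1 + pE_1$. It is
  trivial on $1 + p\Z_p$, and it determines $x$ modulo $p^{-1} E_1$. In
  this way we obtain at least $cp^d$ non-trivial characters of $P$.
  Each of them occurs in an irreducible representation of $G$ of degree
  at most $p^d$.

  Suppose that $\theta_x$ and $\theta_{x'}$ occur in the same
  irreducible representation. By Mackey's formula there is $g \in G$
  such that $\theta_x$ and the $g$-conjugate of $\theta_{x'}$ agree on
  $P \cap gPg^{-1}$. They then agree on $1 + p(E_1 \cap gE_1g^{-1})$,
  and by duality
  $$
  x - gx'g^{-1} \in p^{-1} E_1 + p^{-1} gE_1g^{-1}.
  $$
  Hence some matrix is $1$-elliptic for both $L_1$ and $gL_1$. It
  follows that $gL_1 = L_1$ and that $p^2 x \equiv g (p^2 x') g^{-1}$
  modulo $pE_1$. Now $g$ acts on $L_1/pL_1$ through the stabiliser of
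  the subspace $pL_0/pL_1$. Modulo scalars, this parabolic group has
  order at most $2p^{d-\nu}$. So an irreducible representation of $G$
  contains at most $2p^{d-\nu}$ of our characters.

  Therefore $G$ has at least $cp^\nu/2$ non-trivial irreducible
  representations of degree at most~$p^d$. The series $\sum_p p^{\nu -
  sd}$ diverges at $s = (\nu+1)/d$.
\end{proof}

\section{Clifford theory}\label{sec:clifford}

In this section $p > n^2$ is a prime. We bound
$\zeta_{\SL_n(\Z_p)}(s)$ in terms of the series
$\mcZ_p^{\geq 2}(s)$, with constants independent of $p$.

\subsection{Prerequisites}
By an \emph{order} we mean an open unital subring $A$ of
$\Mat_n(\Z_p)$. Let $J$ be its Jacobson radical. Then $A/J$ is a
product of algebras $\Mat_{m_i}(\F_{q_i})$ with $\sum_i m_i \leq n$. So
$A^\times$ has relative measure between $2^{-n}$ and $1$ in $A$. We use
two facts about the groups $\GL_m(\F_q)$, where $q$ is a power of $p$.
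\begin{enumerate}
\item[(F1)] There is a bijection from the irreducible characters to the
  conjugacy classes, matching linear characters with central classes,
  such that $\chi(1)^2$ and the size of the class of $\chi$ agree up to
  a factor bounded in terms of $m$. This follows from Green's degree
  formula~\cite{Gr55}.
\item[(F2)] The Schur multiplier of a product of such groups has order
  prime to $p$. Indeed, the product of the groups $\SL_m(\F_q)$ has
  index prime to $p$, and for $p \geq 5$ its factors are perfect with
  trivial multiplier~\cite{St81}.
\end{enumerate}

Let $I$ be an ideal of $A$ with $pA \subseteq I \subseteq J$. Every $y
\in I$ has characteristic polynomial congruent to $t^n$ modulo $p$.
Hence $\log$ and $\exp$ are mutually inverse bijections between $1+I$
and $I$. The group $1+I$ is a torsion-free pro-$p$ group of dimension
less than $p$, so it is saturable and potent~\cite{GoKl09}. By the
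Kirillov orbit method~\cite{Go09}, its irreducible characters
correspond bijectively to the $(1+I)$-orbits $\Omega \subseteq
\widehat{I}$, via
\begin{equation}\label{equ:kirillov}
  \theta_\Omega = \lvert \Omega \rvert^{-1/2}
  \sum_{\omega \in \Omega} \omega \circ \log.
\end{equation}
For $\omega \in \widehat{I}$ and $x \in \widehat{A}$ put
$$
A_\omega = \{ a \in A \mid \omega([a,I]) = 1 \}, \qquad
A_x = \{ a \in A \mid x([a,A]) = 1 \}.
$$
These are orders, by the identity
\begin{equation}\label{equ:cyclic}
  [ab,y] = [a,by] + [b,ya].
\end{equation}
The stabiliser of $\omega$ in $A^\times$ is $A_\omega^\times$. In
particular, the $(1+I)$-orbit of $\omega$ has size $\lvert I : I \cap
A_\omega \rvert$.

\subsection{Unit groups of orders}
For an $A^\times$-stable set $\mcS \subseteq \widehat{I}$ we define
$$
\zeta(A,\mcS) = \sum_\chi \chi(1)^{-s}, \qquad
\mcZ(A,\mcS) = \sum_{x \in \widehat{A}, \; x \vert_I \in \mcS}
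\lvert A : A_x \rvert^{-1-s/2}.
$$
The first sum extends over the $\chi \in \Irr(A^\times)$ which lie over
$\theta_\Omega$ for some $\Omega \subseteq \mcS$.

\begin{pro}\label{pro:orders}
  One has $\zeta(A,\mcS) \leq C \mcZ(A,\mcS)$, where $C$ depends only
  on $n$ and $s$.
\end{pro}

\begin{proof}
  We use induction on $\dim_{\F_p}(A/I) \leq n^2$. If $I \neq J$, we
  replace $I$ by $J$ and $\mcS$ by its pre-image in $\widehat{J}$. By
  \eqref{equ:kirillov} this changes neither side. So let $I = J$. Both
  sides are additive in $\mcS$, and we may assume that $\mcS$ is the
  $A^\times$-orbit of a single element $\omega$. Let $\Omega$ be its
  $(1+J)$-orbit, and put $B = A_\omega + J$. The inertia group of
  $\theta_\Omega$ in $A^\times$ is $A_\omega^\times (1+J) = B^\times$.

  First suppose that $B \neq A$. The Clifford correspondence gives
  $$
  \zeta(A,\mcS) = \lvert A^\times : B^\times \rvert^{-s}
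  \zeta(B,\Omega).
  $$
  Let $x \in \widehat{A}$ with $x \vert_J \in \Omega$, and write
  $\perp$ for orthogonality with respect to $x([\cdot,\cdot])$. Then $B
  = J + J^\perp$, whence $A_x \subseteq B^\perp \subseteq J^\perp
  \subseteq B$. So $B^\perp$ is the radical of the form on $B$, and
  $$
  \lvert A : A_x \rvert
  = \lvert A : B \rvert^2 \, \lvert B : B^\perp \rvert.
  $$
  Each character of $B$ has $\lvert A : B \rvert$ extensions to $A$,
  and $\mcS$ is a disjoint union of $\lvert A^\times : B^\times \rvert$
  conjugates of $\Omega$. Thus
  $$
  \mcZ(A,\mcS) = \lvert A^\times : B^\times \rvert \,
  \lvert A : B \rvert^{-1-s} \mcZ(B,\Omega).
  $$
  The two indices agree up to a factor $2^n$, so the claim follows from
  the inductive hypothesis for $(B,J)$.

  Now suppose that $B = A$, so that $\mcS = \Omega$. Put $\bar{A} =
  A/J$. As $1+J$ is a pro-$p$ group, the obstruction to extending
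  $\theta_\Omega$ to $A^\times$ is an element of $p$-power order in the
  Schur multiplier of $\bar{A}^\times$. It vanishes by (F2). By
  Gallagher's theorem \cite[Corollary~6.17]{Is76},
  \begin{equation}\label{equ:gallagher}
    \zeta(A,\Omega) = \lvert \Omega \rvert^{-s/2}
    \zeta_{\bar{A}^\times}(s).
  \end{equation}

  Let $x \in \widehat{A}$ extend $\omega$. Since $A = A_\omega + J$,
  the form $x([\cdot,\cdot])$ has the same radical on $A_\omega$ as on
  $A$. This radical contains $A_\omega \cap J$. The form therefore
  descends to a form $b_x$ on $A_\omega/(A_\omega \cap J) = \bar{A}$,
  and
  $$
  \lvert A : A_x \rvert
  = \lvert \Omega \rvert \, \lvert \bar{A} : \Rad(b_x) \rvert.
  $$
  By \eqref{equ:cyclic}, the map $a \mapsto b_x(a,\cdot)$ is a
  derivation of $\bar{A}$ with values in its dual bimodule. It is
  inner, because $\bar{A}$ is a separable $\F_p$-algebra. So $b_x =
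  \xi([\cdot,\cdot])$ for some character $\xi$ of the additive group
  $\bar{A}$. The extensions of $\omega$ form a torsor under these
  characters, and hence
  $$
  \mcZ(A,\Omega) = \lvert \Omega \rvert^{-s/2}
  \sum\nolimits_\xi \lvert \bar{A} : \bar{A}_\xi \rvert^{-1-s/2},
  $$
  where $\bar{A}_\xi$ is the radical of $\xi([\cdot,\cdot])$. The trace
  form identifies the characters $\xi$ with the elements of $\bar{A}$,
  and the conjugacy class of $\xi$ has size $\lvert \bar{A} :
  \bar{A}_\xi \rvert$ up to a bounded factor. By (F1), the invertible
  elements alone contribute at least $C^{-1} \zeta_{\bar{A}^\times}(s)$
  to the last sum. Comparing with \eqref{equ:gallagher} completes the
  proof.
\end{proof}

\subsection{The groups $\SL_n(\Z_p)$}

\begin{pro}\label{pro:upper_global}
  Let $s > \gamma_n$. There is $\epsilon > 0$ such that
  $\zeta_{\SL_n(\Z_p)}(s) - 1 \leq C p^{-1-\epsilon}$ for all
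  sufficiently large primes $p$.
\end{pro}

\begin{proof}
  Put $G = \SL_n(\Z_p)$, and let $Z$ be the group of scalar matrices in
  $\GL_n(\Z_p)$. Each $\rho \in \Irr(G)$ has at least $(p-1)/n$
  extensions to $ZG$ which are trivial on $1 + p\Z_p$. The group $ZG$
  has index at most $n$ in $\GL_n(\Z_p)$. Consequently, for every
  subset $\mathcal{X} \subseteq \Irr(G)$,
  \begin{equation}\label{equ:SL_GL}
    \sum_{\rho \in \mathcal{X}} \rho(1)^{-s}
    \leq C p^{-1} \sum\nolimits_\chi \chi(1)^{-s}.
  \end{equation}
  Here $\chi$ runs over the irreducible characters of $\GL_n(\Z_p)$
  which are trivial on $1 + p\Z_p$ and lie over a member of
  $\mathcal{X}$.

  First let $\mathcal{X}$ consist of the non-trivial characters which
  factor through $\SL_n(\F_p)$. Then the $\chi$ are non-linear
  characters of $\GL_n(\F_p)$. That group has at most $Cp^k$ conjugacy
  classes with exactly $k$ distinct eigenvalues. Each non-central one
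  has size at least $C^{-1} p^{(n-1)k}$. For $k \geq 2$ this follows
  from \eqref{equ:partition}, and for $k=1$ from the fact that
  non-trivial unipotent classes have dimension at least $2(n-1)$. By
  (F1), the right hand side of \eqref{equ:SL_GL} is at most
  $$
  C p^{-1} \sum_{k=1}^n p^{k(1 - (n-1)s/2)}.
  $$
  This is of the required size, as $s > \gamma_n \geq 2/(n-1)$.

  Now let $\mathcal{X}$ consist of the characters which do not factor
  through $\SL_n(\F_p)$. Take $A = \Mat_n(\Z_p)$ and $I = pA$. Let
  $\mcS$ be the set of non-trivial characters of $I$ which are trivial
  on the scalar matrices. The sum over $\chi$ is then at most
  $\zeta(A,\mcS)$. Identify $\widehat{A}$ with $\Mat_n(\Q_p)/A$. The
  elements which restrict into $\mcS$ are the sums of a traceless
  element of level at least $2$ and one of the $p$ scalars in $p^{-1}
  \Z_p/\Z_p$. So $\mcZ(A,\mcS) = p \mcZ_p^{\geq 2}(s)$. The claim now
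  follows from \eqref{equ:SL_GL} and Propositions~\ref{pro:orders}
  and~\ref{pro:poincare}(2).
\end{proof}

\section{Proofs of Theorems~\ref{thmABC:global}
  and~\ref{thmABC:local}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thmABC:local}]
  We apply \cite[Theorem~B]{AKOV13} to the Lie lattice $\spl_n(\Z)$. It
  provides a number $\alpha_0$ such that $\alpha(\SL_n(\lri)) \leq
  \alpha_0$ for all $\lri$, and such that $\alpha(\SL_n(\Z_p)) =
  \alpha_0$ for a set of primes $p$ of positive density.
  Proposition~\ref{pro:poincare}(1) shows that $\alpha_0 \leq \beta_n$.
  The lower bounds are given by Proposition~\ref{pro:lower_local}.
  Finally, $\nu/d$ equals $16/63 > 2/8$ for $n=8$, and $\nu/d \geq 1/4
  > 2/n$ for $n \geq 9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmABC:global}]
  By \cite[Theorem~1.1]{AKOV16} we may assume that $\Gamma =
  \SL_n(\Z)$. Let $s > \gamma_n$. The archimedean factor in
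  \eqref{equ:euler} converges because $2/n < \gamma_n$. Every other
  factor converges by Theorem~\ref{thmABC:local}, as $\beta_n <
  \gamma_n$. The product converges by
  Proposition~\ref{pro:upper_global}. Hence $\alpha(\Gamma) \leq
  \gamma_n$. The lower bounds are given by
  Proposition~\ref{pro:lower_global}. For $n \geq 9$ we have $\nu + 1 >
  2(n+1)$, so that $(\nu+1)/d > 2/(n-1)$.
\end{proof}

\end{document}
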